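\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem,geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newcommand{\OO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Sch}{\mathcal S}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bA}{\mathbf A}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\silt}{\textbf{silt}\text{-}}
\newcommand{\tilt}{\textbf{tilt}\text{-}}
\newcommand{\sbb}[1]{[\![#1]\!]}
\newcommand{\sqq}[1]{(\!(#1)\!)}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{definition}
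\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{corollary}[defi]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{remark}[defi]{Remark}
\numberwithin{equation}{section}

\title{A generic ring for the unipotent blocks of finite general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a ring $\Gamma_n$, independent of $q$, from which the unipotent $\ell$-blocks of all groups $\GL_n(q)$ with $\ell\nmid q$ are obtained, up to Morita equivalence, by completing and factoring out a central regular sequence. There is no restriction on $\ell$ or on the defect groups. We use this to prove that the unipotent blocks of $\GL_n(q)$ and $\GL_n(q')$ are Morita equivalent over an $\ell$-adic ring whenever $q$ and $q'$ generate the same closed subgroup of $\Z_\ell^\times$. We also show that their posets of tilting complexes depend only on the subgroup generated by $q$ modulo a fixed power of $\ell$, and that every $\ell$-block of $\GL_n(q)$ lifts to a $k\sbb{X}$-order in a separable algebra.
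\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In Green's description \cite{Green} of the characters of $\GL_n(q)$ the prime power $q$ is little more than a parameter. A large part of the representation theory in a characteristic $\ell\nmid q$ is \emph{generic} in the same sense. For instance, the decomposition numbers are controlled by the $q$-Schur algebras of Dipper and James \cite{DJ}. One expects the block algebras themselves to be generic too (see \cite{BMM,Rouquier}). The difficulty is that a $q$-Schur algebra only captures a quotient of a block. The blocks do not form a flat family in the parameter $q$, since their defect groups and the dimensions of their basic algebras are unbounded even when $n$ and $\ell$ are fixed.

Eisele \cite{Eisele} found a way of comparing blocks of different defect. He showed that many blocks with cyclic, dihedral or quaternion defect groups come in infinite families whose members are the reductions modulo $X$ of one ring, equipped with different $k\sbb X$-algebra structures. It follows that the members of such a family have the same poset of tilting complexes. He asked whether other families of blocks arise in this way, and pointed out that this could lead to much stronger finiteness statements than the usual ones. In this paper we show that the unipotent blocks of the groups $\GL_n(q)$ do, provided that the one variable $X$ is replaced by $n$ variables.

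The idea is as follows. A semisimple conjugacy class of $\GL_n(q)$ is a monic polynomial $f$ of degree $n$ whose roots are non-zero and are permuted by $x\mapsto x^q$. We replace $x^q$ by an arbitrary polynomial $g$. Only the remainder of $g$ modulo $f$ matters, so the pairs $(f,g)$ form an affine scheme $\operatorname{Spec}R_n$ of finite type over $\Z$, in whose definition $q$ does not occur. Every cycle of $g$ on the roots of $f$ has a \emph{multiplier}, the product of the values of $g'$ along the cycle. For $x^q$ and a cycle of length $d$ the multiplier is $q^d$. To the pair $(f,g)$ we attach a tensor product of $q$-Schur algebras with these multipliers as parameters, and we show that these algebras can be glued to a module-finite $R_n$-algebra $\Gamma_n$ (Theorem~\ref{thm ring}). The group is recovered by imposing the $n$ equations which say that $g\equiv x^q \pmod f$.

Let $k$ be an algebraically closed field of characteristic $\ell$, and let $\OO$ be the ring of integers of a sufficiently large finite extension $K$ of $\Q_\ell$. We write $B_n(q)$ for the sum of the unipotent blocks of $\OO\GL_n(q)$, and $\bar B_n(q)=k\otimes_\OO B_n(q)$. Throughout, $q$ and $q'$ are prime powers not divisible by $\ell$.

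\begin{mainthm}[A common lift]\label{thm A}
Let $N\geq n$ be a power of $\ell$. For every $u\in(\Z/N\Z)^\times$ there is a completion $\widehat\Gamma_{n,u}$ of $\Gamma_n$ at a maximal ideal of $R_n$ with the following property. For every $q\equiv u\pmod N$ there is an embedding
\[
\iota_q:\ \Z_\ell\sbb{X_1,\ldots,X_n}\longrightarrow Z(\widehat\Gamma_{n,u})
\]
which makes $\widehat\Gamma_{n,u}$ a free module of finite rank, and
\[
\OO\otimes_{\Z_\ell}\widehat\Gamma_{n,u}\big/(\iota_q(X_1),\ldots,\iota_q(X_n))
\quad\text{is Morita equivalent to}\quad B_n(q).
\]
\end{mainthm}

The proof gives an explicit basis and explicit generators for an order Morita equivalent to $B_n(q)$. With these we can prove that the blocks are generic in the following strong sense.

\begin{mainthm}[Morita equivalences]\label{thm B}
If $q$ and $q'$ generate the same closed subgroup of $\Z_\ell^\times$, then $B_n(q)$ and $B_n(q')$ are Morita equivalent over $\OO$. The equivalence matches unipotent characters labelled by the same partition.
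\end{mainthm}

For odd $\ell$ the hypothesis says that $q$ and $q'$ have the same order $e$ modulo $\ell$, and that $q^e-1$ and $q'^e-1$ have the same $\ell$-part. It is the hypothesis under which Broto, M\o ller and Oliver \cite{BMO} showed that the $\ell$-fusion systems of the two groups are equivalent. Note that $q$ and $q'$ may be powers of different primes. The equivalence comes from a perhaps unexpected source. The blocks $B_n(q)$, for varying $n$, form a braided monoidal category, and the absolute Galois group of $\Q$ acts on such structures through the Grothendieck--Teichm\"uller group. This action leaves the underlying category alone, but it changes $q$ into $q^m$, where $m$ is the value of the cyclotomic character.

Theorems~\ref{thm A} and~\ref{thm B} together compare blocks which are not even derived equivalent.

\begin{mainthm}[Tilting bijections]\label{thm C}
Let $N\geq n$ be a power of $\ell$. If $q$ and $q'$ generate the same subgroup of $(\Z/N\Z)^\times$, then there is an isomorphism of posets
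\[
\tilt\bar B_n(q)\stackrel{\sim}{\longleftrightarrow}\tilt\bar B_n(q'),
\]
compatible with a bijection between the blocks on the two sides.
\end{mainthm}

In particular, for odd $\ell$ the poset depends only on $n$, $\ell$ and $e$ as soon as the $\ell$-part of $q^e-1$ is at least $n$. For fixed $n$ and $\ell$, finitely many rings account for all blocks of all groups $\GL_n(q)$, unipotent or not (Corollary~\ref{cor finite}).

The lifts of blocks used in \cite{Eisele} are $k\sbb X$-orders in semisimple algebras. The existence of such lifts for group algebras is the problem of Donald and Flanigan \cite{DF}. Positive answers are known, among other cases, for groups with cyclic or normal abelian Sylow subgroups, for symmetric groups and for the quaternion group (see \cite{GS,BG} and the references there). Moving $x^q$ in a pencil of polynomials gives a positive answer for the general linear groups in every non-defining characteristic.

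\begin{mainthm}[Separable lifts]\label{thm D}
Let $B$ be any block of $\OO\GL_n(q)$. Then $k\otimes_\OO B$ is the reduction modulo $X$ of a $k\sbb X$-order in a separable $k\sqq X$-algebra. Over an algebraic closure of $k\sqq X$ this algebra is a product of matrix algebras whose sizes are the degrees of the irreducible characters in $B$.
\end{mainthm}

\subsection*{Relation to other work}
The passage from a common lift to a bijection of tilting complexes is due to Eisele \cite{Eisele} and Gnedin \cite{Gnedin}, and rests on Rickard's lifting theorems \cite{Rickard}. Unipotent blocks of $\GL_n(q)$ with \emph{abelian} defect groups are understood up to derived equivalence through the work of Turner \cite{Turner}, of Miyachi, and of Chuang and Rouquier \cite{CR}. We do not use these results, and the main point of our theorems is that they include all non-abelian defect groups. For Hecke algebras over a field, the analogue of Theorem~\ref{thm B} is due to Brundan and Kleshchev \cite{BK}.

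The use of induced Gelfand--Graev modules to connect $\GL_n(q)$ with $q$-Schur algebras goes back to \cite{DJ,BDK}. The endomorphism ring of a single Gelfand--Graev module was determined by Helm and Moss \cite{Helm,HM}, and in greater generality by Li and Shotton \cite{LS}. This is an essential input for us. So are the braiding of Joyal and Street \cite{JS} and the twisting of braided categories of Drinfeld \cite{Drinfeld}. The idea of treating $x^q$ as a variable was suggested by the description of representations of finite reductive groups as a categorical trace of Frobenius \cite{Eteve,Zhu}, although we use no geometry of that kind.

\subsection*{Conventions}
Modules are right modules. The field $K$ is enlarged whenever necessary, and its residue field is embedded in $k$. An \emph{order} is an algebra which is free of finite rank over its base ring. We write $\lambda\vDash n$ if $\lambda$ is a sequence of positive integers with sum $n$. A \emph{point} of a commutative ring is a homomorphism to an algebraically closed field.

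\section{Preliminaries}

\subsection{Tilting complexes}
We write $\silt\Lambda$ and $\tilt\Lambda$ for the sets of isomorphism classes of basic silting and tilting complexes over $\Lambda$. They are ordered by setting $T\geq T'$ if $\Hom(T,T'[i])=0$ for all $i>0$. Over a symmetric $k$-algebra the two sets coincide. See \cite[\S2]{Eisele} for the definitions.

\begin{prop}[cf. \cite{Eisele,Gnedin}]\label{prop lift}
Let $\Lambda$ be an order over $S=k\sbb{X_1,\ldots,X_r}$ such that $\bar\Lambda=k\otimes_S\Lambda$ is symmetric. Then reduction is an isomorphism of posets $\silt\Lambda\longrightarrow\tilt\bar\Lambda$.
\end{prop}
\begin{proof}
The Hom-complex of two bounded complexes $T,T'$ of finitely generated projective modules is a bounded complex of free $S$-modules of finite rank. By Nakayama's lemma its highest non-zero cohomology lies in the same degree as that of its reduction. So reduction preserves and reflects the relation $T\geq T'$, and it sends silting complexes to silting, hence tilting, complexes. Conversely, by \cite[Proposition~3.1 and Theorem~3.3]{Rickard} a tilting complex $\bar T$ over $\bar\Lambda$ has a unique lift $T$, this lift is tilting, and $\End(T)$ is an $S$-order reducing to $\End(\bar T)$.
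\end{proof}

Idempotents of $\bar\Lambda$ lift to $\Lambda$. A lift $e$ of a central idempotent is central, because $e\Lambda(1-e)$ and $(1-e)\Lambda e$ reduce to zero. So $\Lambda$ and $\bar\Lambda$ have the same blocks.

\subsection{Symmetric orders}\label{section symmetric}
A trace form on an $\OO$-order is \emph{symmetrising} if the associated bilinear form is perfect. Two such forms differ by a central unit of the order. We need two examples.
\begin{enumerate}
\item If $G$ is a finite group and $P$ is a finitely generated projective $\OO G$-module, then $\tau_G=|G|^{-1}\Tr$ is a symmetrising form on $\End_{\OO G}(P)$. In particular it pairs $\Hom(P,P')$ and $\Hom(P',P)$ perfectly for any two such modules.
\item Let $E=\OO\sbb{y_1,\ldots,y_r}/(F_1,\ldots,F_r)$ be an $\OO$-order in a product of copies of $K$, and let $J=\det(\partial F_i/\partial y_j)$. By a theorem of Tate \cite[Appendix]{MR}, the form $a\mapsto\sum_s a(s)/J(s)$ is symmetrising. Here $s$ runs over the $K$-valued points of $E$.
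\end{enumerate}

\subsection{Schur categories}\label{section schur}
Let $S$ be a commutative ring and $Q\in S$. The Hecke algebra $H_Q(m)$ of the symmetric group has generators $T_i$ with $(T_i-Q)(T_i+1)=0$. The objects of the \emph{Schur category} $\Sch(Q)$ are the finite sequences of non-negative integers, where zeros may be inserted or deleted. The module of morphisms $\mu\to\lambda$ has a basis $\varphi_A$ indexed by the matrices $A=(a_{ij})$ of non-negative integers with row sums $\lambda$ and column sums $\mu$. The structure constants are those of the $q$-Schur algebra, and lie in $\Z[Q]$.

If $Q$ is a unit, then $\lambda$ is the permutation module $x_\lambda H_Q(m)$, where $x_\lambda$ is the sum of the $T_w$ over the Young subgroup \cite{DJ}. If $Q$ is a prime power, then $\varphi_A$ is the incidence matrix of the pairs of flags in $\F_Q^m$ in relative position $A$ \cite{BLM}. Concatenation makes $\Sch(Q)$ a strict monoidal category. The morphisms
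\[
M_{a,b}=\varphi_{(a\ b)},\qquad
\Delta_{a,b}=\varphi_{(a\ b)^\top},\qquad
T_{a,b}=\varphi_{\left(\begin{smallmatrix}0&b\\a&0\end{smallmatrix}\right)},
\]
and their tensor products with identities, are called \emph{merges}, \emph{splits} and \emph{crossings}. If $Q$ is a unit, the crossings define a braiding. The following facts are standard \cite{DJ,BLM,Brundan}, and can be checked by counting flags.
\begin{enumerate}[label={\bfseries(S\arabic*)}]
\item\label{S1} If $\Delta$ splits the $i$-th part into $(a,b)$, then $\Delta\varphi_A=\sum\varphi_{A'}$. Here $A'$ runs over the matrices obtained by writing row $i$ of $A$ as a sum of two consecutive rows with sums $a$ and $b$.
\item\label{S2} If $M$ merges the parts $i$ and $i+1$, and $A''$ is obtained by adding these two rows of $A$, then
\[
M\varphi_A=\prod_{j>j'}Q^{a_{ij}a_{i+1,j'}}\cdot\prod_j\qbin{a_{ij}+a_{i+1,j}}{a_{ij}}_Q\cdot\varphi_{A''}.
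\]
\item\label{S3} $\varphi_A$ is the following composite. Split $\mu$ into the entries of $A$, read by columns. Pass to the reading by rows using a shortest sequence of crossings. Then merge each row.
\item\label{S4} Let $Q$ be a prime power and $S=K$. In each degree there is a trace form $\tau$ with
\[
\tau(\varphi_A\varphi_{B^\top})=\delta_{A,B}\prod_{i<i',\,j>j'}Q^{a_{ij}a_{i'j'}}\Big/\prod_{i,j}\prod_{r=1}^{a_{ij}}(1-Q^r).
\]
It is the trace on the space of functions on flags in $\F_Q^m$, divided by $\prod_{r\leq m}(1-Q^r)$.
\end{enumerate}

We need a version with several parameters. Suppose we are given a finite set of \emph{colours} $c$, each with a degree $d_c\geq1$ and a parameter $Q_c\in S$. A \emph{divisor} is a formal sum $s=\sum_c s_c\cdot c$ with $s_c\in\Z_{\geq0}$, and $\deg s=\sum_c d_cs_c$. Define
\[
J(s)=\prod_c\prod_{j=1}^{s_c}(1-Q_c^j),\qquad
\rho(s,t)=\prod_cQ_c^{s_ct_c},\qquad
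\langle s,t\rangle=\prod_c\qbin{s_c+t_c}{s_c}_{Q_c}.
\]
For a family $\bs=(s_i)$ of divisors we set $J(\bs)=\prod_iJ(s_i)$.

\begin{defi}
The objects of $\Sch_S(\bQ)$ are the finite sequences of divisors. Its morphism spaces are the tensor products, over all colours $c$, of the morphism spaces of $\Sch(Q_c)$ between the $c$-components. For a divisor $m$, let $\Sigma(m)$ be the endomorphism algebra of the direct sum of all sequences of non-zero divisors with sum $m$. Set $H(m)=\bigotimes_cH_{Q_c}(m_c)$.
\end{defi}

The morphism spaces have bases $\varphi_\bA$ indexed by matrices $\bA$ of divisors. The monoidal structure, merges, splits and crossings are defined colour by colour, and
\begin{equation}\label{eqn bubble}
M_{s,t}\Delta_{s,t}=\langle s,t\rangle,\qquad J(s+t)=\langle s,t\rangle J(s)J(t).
\end{equation}
If $\bs$ has sum $m$, then the spaces of morphisms between $\bs$ and the one-term sequence $(m)$ have rank one. The crossings of two single colours satisfy the braid relations and
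\begin{equation}\label{eqn hecke}
T_{c',c}T_{c,c'}=1\quad(c\neq c'),\qquad (T_{c,c}-Q_c)(T_{c,c}+1)=0.
\end{equation}
A sequence of single colours is called a \emph{word}. A word with sum $m$ has endomorphism algebra $H(m)$. Suppose that $S$ is a field, $J(m)\neq0$ and all $Q_c\neq0$. Then every sequence with sum $m$ is a summand of a word, so $\Sigma(m)$ is Morita equivalent to $H(m)$. Both algebras are then split semisimple.

\subsection{Representations of general linear groups}\label{section groups}
Write $G_a=\GL_a(q)$. Harish-Chandra induction, written $\circ$, is a monoidal structure on the direct sum of the module categories of the $G_a$. The \emph{colours attached to $q$} are the orbits $c$ of length $d_c\leq n$ of the map $\xi\mapsto\xi^q$ on the $\ell$-power roots of unity, with $Q_c=q^{d_c}$. Divisors of degree $a\leq n$ then correspond to conjugacy classes of $\ell$-elements of $G_a$. Put
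\[
f_s=\prod_c\prod_{\xi\in c}(x-\xi)^{s_c}\in\OO[x].
\]
Fix a non-trivial character $\psi:\F_q\to\OO^\times$. For $\lambda\vDash a$ consider the character $u\mapsto\psi(\sum u_{i,i+1})$ of the upper unitriangular group, where the sum is over those $i$ which are not partial sums of $\lambda$. Let $\varepsilon_\lambda\in\OO G_a$ be its idempotent, and set $P_\lambda=\varepsilon_\lambda B_a(q)$. Thus $P_a=P_{(a)}$ is the unipotent part of the Gelfand--Graev module. We use the following results.
\begin{enumerate}[label={\bfseries(G\arabic*)}]
\item\label{G1} To each colour $c$ belongs a simple cuspidal $KG_{d_c}$-module $C_c$ of dimension $\prod_{0<j<d_c}(q^j-1)$. Let $C^s$ be the product of the $C_c^{\circ s_c}$, in a fixed order. The simple $KB_a(q)$-modules are the constituents of the $C^s$ with $\deg s=a$, and different $C^s$ have no common constituent \cite{Green,BM}. The compatibility of Harish-Chandra induction with Lusztig series gives $P_\lambda=P_{\lambda_1}\circ\cdots\circ P_{\lambda_r}$.
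\item\label{G2} The standard intertwining operators, suitably rescaled, are isomorphisms $T_{c,c'}:C_c\circ C_{c'}\to C_{c'}\circ C_c$ satisfying the braid relations and \eqref{eqn hecke}. They induce isomorphisms $H(s)\cong\End(C^s)$, under which $T_w$ has trace zero for $w\neq1$ \cite{HL,JS}. In particular $\Tr/\dim C^s$ is a symmetrising form on the $\OO$-form of $H(s)$.
\item\label{G3} $KP_a=\bigoplus_{\deg s=a}V_s$, where $V_s$ is a simple constituent of $C^s$. The module $V_{s_1}\circ\cdots\circ V_{s_r}$ contains $V_{s_1+\cdots+s_r}$ exactly once \cite[\S9]{Zelevinsky}.
\item\label{G4} By \ref{G3}, $\End(P_a)$ is a ring of functions on the set of divisors of degree $a$. It is the $\OO$-algebra generated by the coefficients of $f_s$, regarded as functions of $s$ \cite{Helm,HM,LS}.
\end{enumerate}

\section{Polynomials with permuted roots}

For a monic polynomial $f$ and a polynomial $h$ over a commutative ring $S$, let $h_*f$ be the characteristic polynomial of multiplication by $h$ on $S[x]/(f)$. Its roots are the images under $h$ of the roots of $f$. It is multiplicative in $f$, and depends only on $h$ modulo $f$.

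Suppose that $S$ is an algebraically closed field and $h_*f=f$. Then $h$ permutes the distinct roots of $f$ and preserves their multiplicities. We take the cycles $c$ of this permutation as colours, with
\[
d_c=|c|,\qquad Q_c=\prod_{\xi\in c}h'(\xi).
\]
In this way $f$ becomes a divisor $m$. Factorisations $f=\prod f_i$ with $h_*f_i=f_i$ correspond to decompositions $m=\sum s_i$. If $m_c\geq2$, then $Q_c$ depends only on $h$ modulo $f$. If $m_c=1$, then $\Sigma(m)$ does not depend on $Q_c$. So $\Sigma(m)$ depends only on $f$ and on $h$ modulo $f$.

\begin{lemma}\label{lemma jacobian}
The map $f\mapsto f-h_*f$ on the affine space of monic polynomials of a given degree has Jacobian determinant $J(m)$ at a solution of $h_*f=f$ with divisor $m$.
\end{lemma}
\begin{proof}
By Hensel's lemma a deformation of $f$ factors uniquely into deformations $f_\xi$ of the factors $(x-\xi)^{m_c}$, where $\xi\in c$. We use as formal coordinates the elementary symmetric functions $e_{\xi,j}$, $1\leq j\leq m_c$, of the differences between the roots of $f_\xi$ and $\xi$. Under $h_*$ the function $e_{h(\xi),j}$ pulls back to
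\begin{equation}\label{eqn triangular}
h'(\xi)^je_{\xi,j}+(\text{symmetric functions of degree}>j).
\end{equation}
So the differential of $h_*$ is block triangular. For each $c$ and $j$ it has one diagonal block, a cyclic monomial matrix whose non-zero entries have product $Q_c^j$. This block contributes the factor $1-Q_c^j$.
\end{proof}

\begin{defi}
Let $\nu=(\nu_i)$ be a finite family of non-negative integers with sum $n$. Let $f_i$ be the generic monic polynomial of degree $\nu_i$, and let $g=t_1+t_2x+\cdots+t_nx^{n-1}$. Define
\[
R_\nu=\Z[\text{coefficients of the }f_i,\ t_1,\ldots,t_n]\big/(\text{coefficients of the }f_i-g_*f_i).
\]
We write $R_n=R_{(n)}$ and $f=\prod f_i$.
\end{defi}

If $\nu'$ refines $\nu$, then multiplying polynomials makes $R_{\nu'}$ a finite $R_\nu$-algebra. A point $y=(f,g)$ of $R_n$ determines colours, a divisor $m_y$ and an algebra $\Sigma_y=\Sigma(m_y)$. The points of $R_\nu$ above $y$ are the families of divisors $(s_i)$ with sum $m_y$ and $\deg s_i=\nu_i$.

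\begin{lemma}\label{lemma reduced}
The ring $R_\nu$ is reduced.
\end{lemma}
\begin{proof}
Fix an algebraically closed field, and consider the points $y$ of $R_n$ with given cycle lengths $d_c$ and multiplicities $m_c$. By Hermite interpolation they are parametrised by the $\sum d_c$ distinct roots together with the Taylor coefficients of $g$ of orders $1,\ldots,m_c-1$ at each root in $c$. This is an open subset of an affine space of dimension $\sum d_cm_c=n$. Hence all fibres of $R_\nu$ over $\Z$ have dimension at most $n$. As $R_\nu$ is given by $n$ equations in $2n$ variables, it is flat over $\Z$ and its fibres are complete intersections. It is therefore enough to show that the fibres are smooth outside a subset of dimension less than $n$.

The condition that $Q_c^j=1$ for some $1\leq j\leq n$ and some $c$ with $m_c\geq2$ defines such a subset. For a point $y$ outside it, choose $h\equiv g\pmod f$ whose derivative vanishes at all simple roots of $f$. Then $J(m_y)\neq0$, where $J$ is computed using $h$. Keeping $h$ fixed, replace the coordinates $t_j$ by the coordinates $X_j$ defined by
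\begin{equation}\label{eqn change}
g\equiv h+X_1+X_2x+\cdots+X_nx^{n-1}\pmod f.
\end{equation}
The equations of $R_\nu$ become $f_i=(h+\sum X_jx^{j-1})_*f_i$. By Lemma~\ref{lemma jacobian}, their Jacobian with respect to the coefficients of the $f_i$ is invertible at every point above $y$.
\end{proof}

The next lemma says that the structure constants in \ref{S2} vary algebraically with $y$, even though the set of colours jumps.

\begin{lemma}\label{lemma transfer}
\begin{enumerate}
\item For $i\neq j$ there is an element of $R_\nu$ whose value at every point $\bs$ is $\rho(s_i,s_j)$.
\item Let $\nu'$ be obtained from $\nu$ by replacing $\nu_i$ by two parts $a$ and $b$, and let $r\in R_{\nu'}$. There is an $r^\natural\in R_\nu$ such that at every point
\[
r^\natural(\ldots,s_i,\ldots)=\sum_{s+t=s_i,\ \deg s=a}\langle s,t\rangle\, r(\ldots,s,t,\ldots).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
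(1) Take the product of the divided differences $(g(\xi)-g(\eta))/(\xi-\eta)$ over the roots $\xi$ of $f_i$ and $\eta$ of $f_j$. It is an integral polynomial in the coefficients of $f_i$, $f_j$ and $g$. At a point, $g$ permutes the pairs with $\xi\neq\eta$, so their factors multiply to $1$. The pairs with $\xi=\eta$ give $\rho(s_i,s_j)$.

(2) Let $L$ be the $R_\nu$-algebra representing all factorisations $f_i=uv$ into monic polynomials of degrees $a$ and $b$. It is free of finite rank, since polynomials symmetric in $a$ and in $b$ variables form a free module over polynomials symmetric in all $a+b$ variables. As $g_*f_i=f_i$, the rule $(u,v)\mapsto(g_*u,g_*v)$ defines an $R_\nu$-algebra endomorphism $\gamma$ of $L$. The ring $R_{\nu'}$ is a quotient of $L$. Choose a preimage $\tilde r\in L$ of $r$ and define
\[
r^\natural=\Tr_{L/R_\nu}(z\mapsto\tilde r\cdot\gamma(z)).
\]
We evaluate this at a point. The fibre of $L$ is a product of local algebras, one for each factorisation of $f_i$. Only the factorisations fixed by $g_*$ contribute to the trace, and these are the decompositions $s_i=s+t$.

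The local algebra at $(s,t)$ is a tensor product $\bigotimes_\xi L_\xi$ over the distinct roots. For $\xi\in c$, the algebra $L_\xi$ represents the factorisations of $(x-\xi)^{s_c+t_c}$ into factors of degrees $s_c$ and $t_c$. It is graded by the degree of symmetric functions in the roots minus $\xi$, and its Hilbert polynomial is the Gaussian binomial coefficient $\qbin{s_c+t_c}{s_c}$. By \eqref{eqn triangular}, $\gamma$ maps $L_{g(\xi)}$ to $L_\xi$, respects the descending filtrations by degree, and is multiplication by $g'(\xi)^j$ on the $j$-th graded piece. The element $\tilde r$ acts on the associated graded algebra as the scalar $r(\ldots,s,t,\ldots)$.

A map which permutes tensor factors cyclically has the same trace as the composite around the cycle. So the trace of $\gamma$ on $\bigotimes_{\xi\in c}L_\xi$ is the Hilbert polynomial evaluated at $Q_c$. The product over all $c$ is $\langle s,t\rangle$.
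\end{proof}

\section{The generic ring and its reductions}

Let $A$ run over the matrices of non-negative integers with total sum $n$ and without zero rows or columns. Regarding $A$ as a family of integers we have a ring $R_A$. Define the $R_n$-module
\[
\Gamma_n=\bigoplus_AR_A\,\varphi_A,
\]
where the $\varphi_A$ are formal symbols. For a point $y$ of $R_n$ define
\[
\ev_y:\ \Gamma_n\longrightarrow\Sigma_y,\qquad r\varphi_A\mapsto\sum_\bA r(\bA)\,\varphi_\bA .
\]
The sum runs over the points of $R_A$ above $y$, that is, the matrices of divisors with total sum $m_y$ and with degrees given by $A$. If $A$ is diagonal with diagonal $\lambda$, we write $1_\lambda=\varphi_A$ and call the elements of $R_\lambda1_\lambda$ \emph{dots}. We call $\varphi_A\in\Gamma_n$ a merge, split or crossing if $A$ is the matrix of one.

\begin{thm}\label{thm ring}
There is a unique $R_n$-algebra structure on $\Gamma_n$ for which all maps $\ev_y$ are ring homomorphisms. The ring $\Gamma_n$ is generated by dots, merges and splits.
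\end{thm}
\begin{proof}
By Lemma~\ref{lemma reduced} the maps $\ev_y$ embed $\Gamma_n$ into $\prod_y\Sigma_y$, where we take one point $y$ for each prime ideal of $R_n$. Let $\Gamma'$ be the subring of this product generated by dots, merges and splits. We have to show that $\Gamma'=\Gamma_n$.

First we show that $\Gamma_n$ is stable under left multiplication by the generators. For a dot $r'1_\lambda$, where $\lambda$ is the sequence of row sums of $A$, we have $r'1_\lambda\cdot r\varphi_A=r'r\varphi_A$. For a split, \ref{S1} applied to each colour gives $\Delta\cdot r\varphi_A=\sum_{A'}r\varphi_{A'}$, using the maps $R_A\to R_{A'}$. For a merge, \ref{S2} gives
\[
\ev_y(M)\ev_y(r\varphi_A)=\sum_{\bA=(s_{ij})}r(\bA)\prod_{j>j'}\rho(s_{ij},s_{i+1,j'})\prod_j\langle s_{ij},s_{i+1,j}\rangle\cdot\varphi_{\bA''}.
\]
By Lemma~\ref{lemma transfer}(1) the factors $\rho$ can be absorbed into $r$. Applying Lemma~\ref{lemma transfer}(2) once for each column gives an $r''\in R_{A''}$, independent of $y$, such that the right hand side is $\ev_y(r''\varphi_{A''})$. Since $1=\sum_\lambda1_\lambda$ lies in $\Gamma_n$, it follows that $\Gamma'\subseteq\Gamma_n$.

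Conversely, apply \ref{S3} to each colour, using the same sequence of crossings for all colours. This writes $r\varphi_A$ as the composite of splits, the dot $r$, crossings and merges. So it remains to show that crossings lie in $\Gamma'$. By \ref{S1},
\[
\Delta_{b,a}M_{a,b}=T_{a,b}+\sum_{j\geq1}\varphi_{\left(\begin{smallmatrix}j&b-j\\a-j&j\end{smallmatrix}\right)},
\]
where we have suppressed the parts which are not affected. The only crossing in the factorisation of the $j$-th summand is $T_{a-j,b-j}$. The claim follows by induction on $a$.
\end{proof}

\begin{remark}
For $n=2$ the scheme $\operatorname{Spec}R_2$ has three components. Generically, $g$ fixes two distinct roots of $f$, or swaps them, or fixes a double root. They correspond to the principal series, the cuspidal characters, and the linear and Steinberg characters of $\GL_2(q)$. Lemma~\ref{lemma transfer} gives $M_{1,1}\Delta_{1,1}=1+t_2$, which takes the values $2$, $0$ and $1+Q$ on the three components.
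\end{remark}

\begin{defi}
Let $S$ be a complete noetherian local ring with residue field of characteristic $\ell$, and let $h\in S[x]$ reduce to $x^q$. Let $E_\nu(h)$ be the completion of
\[
S[\text{coefficients of the }f_i]\big/(\text{coefficients of the }f_i-h_*f_i)
\]
at the closed point given by $f_i=(x-1)^{\nu_i}$. Make $E_n(h)=E_{(n)}(h)$ an $R_n$-algebra by sending $g$ to the remainder of $h$ modulo $f$, and set $\Gamma(h)=E_n(h)\otimes_{R_n}\Gamma_n$.
\end{defi}

Since $(x-1)^n$ has only one factorisation of each type, we have $E_n(h)\otimes_{R_n}R_\nu=E_\nu(h)$. Hence
\[
\Gamma(h)=\bigoplus_AE_A(h)\,\varphi_A.
\]

\begin{prop}\label{prop reductions}
\begin{enumerate}
\item The algebras $E_\nu(h)$ and $\Gamma(h)$ are $S$-orders.
\item Let $S\to\Omega$ be a point. Suppose that $J(m_y)\neq0$ for all $\Omega$-valued points $y$ of $\Omega\otimes_SE_n(h)$, where $J$ is computed using $h$. Then the maps $\ev_y$ induce an isomorphism $\Omega\otimes_S\Gamma(h)\cong\prod_y\Sigma_y$.
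\item Let $S=\Z_\ell\sbb{X_1,\ldots,X_n}$ and $h=x^q+\sum_jX_jx^{j-1}$. Then $\Gamma(h)$ is isomorphic, as a ring, to the completion of $\Gamma_n$ at a maximal ideal of $R_n$. If $N\geq n$ is a power of $\ell$, this maximal ideal depends only on $q$ modulo $N$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Over a field there are only finitely many points of period at most $n$ for $x\mapsto x^q$. So the reduction of $E_\nu(h)$ to the residue field of $S$ is artinian. It is defined by $n$ equations in $n$ variables, which therefore form a regular sequence. It follows that $E_\nu(h)$ is finite and flat over $S$.

(2) By Lemma~\ref{lemma jacobian} each $\Omega\otimes_SE_A(h)$ is \'etale, so it is the ring of all functions on its set of points. These points, for all $A$ together, index the basis elements $\varphi_\bA$ of $\prod_y\Sigma_y$.

(3) The change of variables \eqref{eqn change}, with $x^q$ in place of $h$, identifies $E_n(h)$ with the completion of $R_n$ at the $\F_\ell$-valued point given by $f=(x-1)^n$ and $g\equiv x^q\pmod f$. Over $\F_\ell$ the polynomial $(x-1)^n$ divides $(x-1)^N=x^N-1$. So this point depends only on $q$ modulo $N$.
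\end{proof}

Now take $S=\OO$ and $h=x^q$, and abbreviate
\[
E_\nu=E_\nu(x^q),\qquad \Lambda_q=\Gamma(x^q).
\]
The periodic points of $x^q$ which are congruent to $1$ are the $\ell$-power roots of unity. A cycle $c$ of such roots has multiplier $\prod_{\xi\in c}q\xi^{q-1}=q^{d_c}$. So we recover the colours attached to $q$ in \S\ref{section groups}, and $J$ never vanishes. Therefore $E_\nu$ is a ring of $\OO$-valued functions on the set of families $\bs$ with $\deg s_i=\nu_i$, generated over $\OO$ by the coefficients of the $f_{s_i}$. Moreover
\begin{equation}\label{eqn order}
\Lambda_q=\bigoplus_AE_A\varphi_A\quad\text{is an $\OO$-order in}\quad\prod_{\deg s=n}\Sigma(s),
\end{equation}
where the $\Sigma(s)$ are formed over $K$. It is generated by merges, splits and the dots $E_\lambda1_\lambda$. By Lemma~\ref{lemma jacobian} and \S\ref{section symmetric}(2),
\begin{equation}\label{eqn residue}
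r\mapsto\sum_\bs r(\bs)/J(\bs)\quad\text{is a symmetrising form on }E_\nu .
\end{equation}

\begin{lemma}\label{lemma selfdual}
Let $\tau$ be the trace form on $\prod_s\Sigma(s)$ given on each factor by the tensor product of the forms in \ref{S4}. Then $\tau$ is a symmetrising form on $\Lambda_q$.
\end{lemma}
\begin{proof}
Identify $E_{A^\top}$ with $E_A$. By \ref{S4} we have
\[
\tau(r\varphi_A\cdot r'\varphi_{B^\top})=\delta_{A,B}\sum_\bA r(\bA)r'(\bA)\rho_A(\bA)/J(\bA),
\]
where $\rho_A$ is a product of functions $\rho(s_{ij},s_{i'j'})$. By Lemma~\ref{lemma transfer}(1) it lies in $E_A$. Its values are powers of $q$, so it is a unit. Now use \eqref{eqn residue}.
\end{proof}

\section{Lifts for unipotent blocks}

In this section we show that $\Lambda_q$ is Morita equivalent to $B_n(q)$. We first give a way of recognising $\Lambda_q$ inside a monoidal category, which will be used again in \S\ref{section galois}. The colours are those attached to $q$.

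\begin{defi}
Let $\mathcal C$ be an additive, idempotent complete, $K$-linear monoidal category. A \emph{Hecke system for $q$} in $\mathcal C$ consists of objects $C_c$ and isomorphisms $T_{c,c'}:C_c\otimes C_{c'}\to C_{c'}\otimes C_c$ satisfying the braid relations and \eqref{eqn hecke}, subject to the following condition. For $C^s=\bigotimes_cC_c^{\otimes s_c}$ the induced map $H(s)\to\End(C^s)$ is bijective, and $\Hom(C^s,C^t)=0$ for $s\neq t$.
\end{defi}

A Hecke system defines a fully faithful monoidal functor
\[
F:\ \Sch_K(\bQ)\longrightarrow\mathcal C .
\]
Indeed, the braid relations and \eqref{eqn hecke} reduce any composite of crossings between two words to a linear combination of reduced composites, one for each colour-preserving permutation. In $\Sch_K(\bQ)$ these form a basis. So the relations present the full monoidal subcategory of words, and $F$ is defined there. It is fully faithful there because every word is isomorphic to a sorted one. Finally, every object is a summand of a word. The object $F(s)$ is the summand of $C^s$ on which all crossings of two copies of a colour $c$ act as $Q_c$.

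\begin{lemma}[Recognition]\label{lemma recognition}
Given a Hecke system for $q$, set $W_a=\bigoplus_{\deg s=a}F(s)$ and $W_\lambda=W_{\lambda_1}\otimes\cdots\otimes W_{\lambda_r}$. Suppose that for $a,b\geq1$ with $a+b\leq n$ we are given morphisms
\[
M'_{a,b}:W_a\otimes W_b\to W_{a+b},\qquad\Delta'_{a,b}:W_{a+b}\to W_a\otimes W_b .
\]
Assume that the $M'_{a,b}$ are associative, and that their components satisfy
\[
M'_{s,t}\Delta'_{s,t}=u_{a,b}(s,t)\cdot\langle s,t\rangle\qquad\text{for some }u_{a,b}\in E_{(a,b)}^\times .
\]
Then there is an isomorphism $F':K\Lambda_q\to\End(\bigoplus_{\lambda\vDash n}W_\lambda)$ which agrees with $F$ on the endomorphisms of each sequence of divisors. It maps $\Lambda_q$ onto the $\OO$-algebra generated by the $E_\lambda$ and all maps $1\otimes M'_{a,b}\otimes1$ and $1\otimes\Delta'_{a,b}\otimes1$.
\end{lemma}
Here the last two kinds of maps include the necessary associativity constraints of $\mathcal C$.
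\begin{proof}
The relevant morphism spaces are one-dimensional, so $M'_{s,t}=\alpha(s,t)F(M_{s,t})$ for a scalar $\alpha(s,t)$. This scalar is non-zero because $M'_{s,t}\Delta'_{s,t}\neq0$. By \eqref{eqn bubble} we then have $\Delta'_{s,t}=u_{a,b}(s,t)\alpha(s,t)^{-1}F(\Delta_{s,t})$.

By associativity, all ways of merging a sequence $\bs$ into a single divisor using $M'$ give the same morphism. It is a non-zero multiple $\alpha(\bs)$ of the corresponding morphism formed using $F(M)$, and
\[
\alpha(\ldots,s,t,\ldots)=\alpha(s,t)\cdot\alpha(\ldots,s+t,\ldots).
\]
For $\varphi:\bs\to\bt$ define $F'(\varphi)=\alpha(\bs)\alpha(\bt)^{-1}F(\varphi)$. This is an isomorphism of $K$-algebras. It does not change the dots. It sends merges to the maps $1\otimes M'_{a,b}\otimes1$, and splits to the maps $1\otimes u_{a,b}^{-1}\Delta'_{a,b}\otimes1$. The claim follows since dots, merges and splits generate $\Lambda_q$.
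\end{proof}

We now construct merges and splits for the groups. Note that $\End(P_a)=E_a$ by \ref{G4}, and that $E_{(a,b)}=E_a\otimes_\OO E_b$ acts on $P_{(a,b)}=P_a\circ P_b$.

\begin{lemma}\label{lemma group merges}
There are associative maps $M'_{a,b}:P_{(a,b)}\to P_{a+b}$ and maps $\Delta'_{a,b}:P_{a+b}\to P_{(a,b)}$ such that
\[
\Hom(P_{(a,b)},P_{a+b})=M'_{a,b}E_{(a,b)},\qquad\Hom(P_{a+b},P_{(a,b)})=E_{(a,b)}\Delta'_{a,b}.
\]
\end{lemma}
\begin{proof}
This is the usual computation of the Harish-Chandra restriction of a Gelfand--Graev module. Write $G=G_{a+b}$ and $\varepsilon=\varepsilon_{(a+b)}$. Let $L=G_a\times G_b$, and let $U$ be the unipotent radical of the corresponding standard parabolic subgroup. Then $\varepsilon_{(a,b)}=\varepsilon_Le_U$, where $e_U$ is the average over $U$ and $\varepsilon_L=\varepsilon_{(a)}\otimes\varepsilon_{(b)}$. Let $w_{a,b}$ be the permutation matrix which moves the first $a$ basis vectors past the last $b$, preserving the order in both groups. Then $\varepsilon w_{a,b}\varepsilon_L=\varepsilon w_{a,b}$. Define $M'_{a,b}$ and $\Delta'_{a,b}$ as left multiplication by
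\[
\varepsilon w_{a,b}\varepsilon_{(a,b)}\qquad\text{and}\qquad\varepsilon_{(a,b)}w_{a,b}^{-1}\varepsilon .
\]

By the Bruhat decomposition, $\varepsilon\OO Ge_U$ is the sum of the spaces $\varepsilon we_U\OO L$ over the permutation matrices $w$. We have $\varepsilon we_U=0$ if $wUw^{-1}$ contains a simple root subgroup, that is, if $w^{-1}(i)\leq a<w^{-1}(i+1)$ for some $i$. This leaves only $w\in w_{a,b}L$. Hence
\[
\varepsilon\OO G\varepsilon_{(a,b)}=\varepsilon w_{a,b}\varepsilon_{(a,b)}\cdot\varepsilon_L\OO L\varepsilon_L .
\]
Passing to unipotent blocks gives the first equality, and the second one is symmetric.

The composite $M'_{a+b,c}(M'_{a,b}\circ1)$ is left multiplication by
\[
\varepsilon_{(a+b+c)}\,w_{a+b,c}\,\varepsilon_{(a+b,c)}\,(w_{a,b}\times1)\,\varepsilon_{(a,b,c)} .
\]
The middle idempotent can be omitted. Indeed, its Levi factor is absorbed on the left, while the average over its unipotent radical commutes with $w_{a,b}\times1$ and is absorbed on the right. What remains in the middle is the permutation matrix reversing the order of the three blocks. The other composite gives the same matrix, which proves associativity.
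\end{proof}

\begin{thm}\label{thm identification}
The module $P=\bigoplus_{\lambda\vDash n}P_\lambda$ is a progenerator for $B_n(q)$. There is an isomorphism $\Lambda_q\cong\End(P)$ which identifies the dots with the action of the $E_\lambda$ on the $P_\lambda$.
\end{thm}
\begin{proof}
For the first claim we recall the standard argument showing that $Y\varepsilon_\lambda\neq0$ for some $\lambda$, for any non-zero module $Y$. We only use the action of the mirabolic subgroup $G_{n-1}\ltimes\F_q^{n-1}$. Some character of $\F_q^{n-1}$ occurs in $Y$. After conjugation by $G_{n-1}$ it is trivial or equal to $v\mapsto\psi(v_{n-1})$. In both cases its eigenspace is a module for the mirabolic subgroup of $G_{n-1}$, and we conclude by induction.

By \ref{G1} and \ref{G2} the cuspidal modules form a Hecke system for $q$. For any colour $c$ we may replace $T_{c,c}$ by $Q_c-1-T_{c,c}$. This is an automorphism of the Hecke algebras, and it does not change their $\OO$-forms. The braid relations involving $c$ twice and another colour once are preserved, because they are linear in $T_{c,c}$ and also hold with $1$ in its place. We may therefore assume that $T_{c,c}$ acts as $Q_c$ on $V_{2c}$ whenever $2d_c\leq n$. By \ref{G3}, the $Q_c$-eigenspace of each crossing $T_{c,c}$ on $C^s$ then contains the unique copy of $V_s$. So $F(s)\cong V_s$ for $\deg s\leq n$, and $W_\lambda\cong KP_\lambda$.

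Take $M'$ and $\Delta'$ from Lemma~\ref{lemma group merges}, and let $\beta(s,t)$ be the scalar $M'_{s,t}\Delta'_{s,t}$. By \ref{G3} the two cyclic $E_{(a,b)}$-modules in that lemma have the same $\OO$-rank as $E_{(a,b)}$, so they are free. Put $\omega(s)=\dim V_s/|G_{\deg s}|$. By \S\ref{section symmetric}(1), the forms
\[
r\mapsto\sum_sr(s)\,\omega(s)\qquad\text{and}\qquad
r\mapsto\tau_{G_{a+b}}(M'_{a,b}\,r\,\Delta'_{a,b})=\sum_{s,t}r(s,t)\,\beta(s,t)\,\omega(s+t)
\]
are symmetrising on $E_{a+b}$ and $E_{(a,b)}$, respectively. Comparing with \eqref{eqn residue}, we see that $\omega(s)J(s)$ is a unit of $E_{a+b}$ and that $\beta(s,t)\omega(s+t)J(s)J(t)$ is a unit of $E_{(a,b)}$. By \eqref{eqn bubble} it follows that $\beta(s,t)/\langle s,t\rangle$ is a unit of $E_{(a,b)}$. So Lemma~\ref{lemma recognition} applies. We may regard $\Lambda_q\subseteq\End(P)$ as orders in the same split semisimple $K$-algebra.

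These orders are self-dual with respect to $\tau$ and $\tau_{G_n}$, respectively, by Lemma~\ref{lemma selfdual} and \S\ref{section symmetric}(1). Write $\tau_{G_n}=\tau(z\,\cdot\,)$ with $z$ central. We claim that all eigenvalues of $z$ lie in $\OO^\times$. Every simple component meets one of the algebras $H(s)=\End(C^s)$, so we can check this there. Put $\kappa=\prod_c(1-Q_c)^{s_c}$. By \ref{S4}, $\kappa\tau$ is a symmetrising form on the $\OO$-form of $H(s)$. By \ref{G1}, $\kappa\dim C^s/|G_n|$ is a power of $q$ up to sign. So $\kappa\tau_{G_n}$ is a symmetrising form on the same order, by \ref{G2}. This proves the claim.

Taking duals with respect to $\tau$ gives
\[
z\End(P)\subseteq\Lambda_q\subseteq\End(P).
\]
Multiplication by $z$ has determinant in $\OO^\times$, so both inclusions are equalities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm A}]
Let $\widehat\Gamma_{n,u}$ be the completion in Proposition~\ref{prop reductions}(3), and let $\iota_q$ be the $\Z_\ell\sbb{X_1,\ldots,X_n}$-algebra structure given there. It makes $\widehat\Gamma_{n,u}$ an order by Proposition~\ref{prop reductions}(1). Setting all $X_j$ to zero and extending scalars to $\OO$ gives $\Lambda_q$, which is Morita equivalent to $B_n(q)$ by Theorem~\ref{thm identification}.
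\end{proof}

\section{Morita equivalences between unipotent blocks}\label{section galois}

We use the following result of Drinfeld \cite[\S4]{Drinfeld}; see also Ihara \cite{Ihara}. Let $\widehat F_2$ be the free profinite group on two generators.

\begin{thm}[Drinfeld]\label{thm drinfeld}
For every $m\in\widehat\Z^\times$ there is an element $\Phi$ of the closed commutator subgroup of $\widehat F_2$ with the following property. Let $\mathcal B$ be a strict $\OO$-linear braided monoidal category with finitely generated morphism modules. Denote its braiding by $T$, and set $D_{U,V}=T_{V,U}T_{U,V}$. Then the same category with the same tensor product functor is a braided monoidal category $\mathcal B^\dagger$, with associativity constraint and braiding
\[
\Phi(D_{U,V}\otimes1,\ 1\otimes D_{V,W})\qquad\text{and}\qquad T_{U,V}D_{U,V}^{(m-1)/2}.
\]
For every object $U$, the images of the two braid group actions on $U^{\otimes r}$ have the same closure in $\Aut(U^{\otimes r})$.
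\end{thm}

The formulas make sense because the automorphism groups in $\mathcal B$ are profinite. The pair $(m,\Phi)$ is the image in the Grothendieck--Teichm\"uller group $\widehat{GT}$ of an element of $\operatorname{Gal}(\bar\Q/\Q)$ with cyclotomic character $m$. The equations defining $\widehat{GT}$ are the pentagon and hexagon axioms for $\mathcal B^\dagger$. The last assertion holds because the two actions differ by the automorphism of the profinite braid group attached to $(m,\Phi)$.

\begin{thm}\label{thm twist}
If $q$ and $q'$ generate the same closed subgroup of $\Z_\ell^\times$, then there is an isomorphism of $\OO$-algebras $\Lambda_{q'}\cong\Lambda_q$ which is the identity on dots.
\end{thm}
\begin{proof}
Choose $m\in\widehat\Z^\times$ with $q'=q^m$ in $\Z_\ell^\times$. The maps $\xi\mapsto\xi^q$ and $\xi\mapsto\xi^{q'}$ have the same orbits on the $\ell$-power roots of unity. So $q$ and $q'$ have the same colours and the same rings of functions $E_\nu$. We mark the data which do change with a prime. In particular $Q'_c=Q_c^m$. By \eqref{eqn residue}, both $J$ and $J'$ define symmetrising forms on $E_a$, so $J/J'\in E_a^\times$. Hence \eqref{eqn bubble} gives
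\begin{equation}\label{eqn unit}
\langle s,t\rangle/\langle s,t\rangle'\in E_{(a,b)}^\times .
\end{equation}

Apply Theorem~\ref{thm drinfeld} to $\mathcal B=\Sch_\OO(\bQ)$. Let $\mathcal C$ be obtained from $\mathcal B^\dagger$ by extending scalars to $K$ and adjoining direct sums and summands. We will apply Lemma~\ref{lemma recognition} for $q'$ in $\mathcal C$.

\emph{The single colours, with the new braiding, form a Hecke system for $q'$.} The braid relations hold because $\mathcal C$ is braided. For $c\neq c'$ we have $D_{c,c'}=1$, so these crossings have not changed. The new crossing of $c$ with itself is $T_{c,c}^m$. It is diagonalisable over $K$, with eigenvalues $Q_c^m=Q_c'$ and $(-1)^m=-1$. So \eqref{eqn hecke} holds for $q'$. The $\OO$-algebra generated by the new crossings on $c^{\otimes r}$ is closed and contains their inverses. By the last part of Theorem~\ref{thm drinfeld} it contains the old crossings. Thus $H_{Q'_c}(r)\to\End(c^{\otimes r})$ is onto, and it is bijective since both sides have dimension $r!$. The morphism spaces and the tensor product functor have not changed, so the remaining conditions follow.

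\emph{The resulting functor satisfies $F(s)\cong(s)$.} The object $(s)$ is a summand of $C^s$, and $\Hom(C^s,(s))$ is a one-dimensional module over $\End(C^s)$. An old crossing $T_i$ of two copies of $c$ acts on it as $Q_c$. The corresponding new crossing is conjugate to $T_i^m$, so it acts as $Q'_c$. This identifies $(s)$ with $F(s)$. Therefore $W_\lambda$ is the direct sum of the sequences of divisors with degrees $\lambda$, and $\End(\bigoplus_\lambda W_\lambda)=K\Lambda_q$.

\emph{The old merges are associative in $\mathcal C$.} The new associativity constraint on $(s_1,s_2,s_3)$ is a limit of products of commutators of automorphisms of this object. It therefore acts trivially on the one-dimensional space of morphisms to $(s_1+s_2+s_3)$.

So we can take the old merges and splits for $M'$ and $\Delta'$. By \eqref{eqn bubble} and \eqref{eqn unit} they satisfy the hypotheses of Lemma~\ref{lemma recognition} for $q'$. We obtain an isomorphism $F':K\Lambda_{q'}\to K\Lambda_q$ which is the identity on dots.

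\emph{The map $F'$ sends $\Lambda_{q'}$ into $\Lambda_q$.} The image of $\Lambda_{q'}$ is generated by dots, and by merges and splits of $\Lambda_q$ composed with the rebracketing automorphisms of the $W_\lambda$ in $\mathcal C$. Such an automorphism is a limit of words in double braidings of adjacent groups of tensor factors of $W_\lambda$. A double braiding of this kind is a product of crossings of $\Lambda_q$, so it lies in the order $1_\lambda\Lambda_q1_\lambda$. It is invertible in the larger order $\End_{\mathcal B}(W_\lambda)$, and hence in $1_\lambda\Lambda_q1_\lambda$. The unit group of that order is closed, so it contains the rebracketing automorphisms.

We have found an embedding $\Lambda_{q'}\to\Lambda_q$, and by symmetry there is an embedding $\Lambda_q\to\Lambda_{q'}$. Their composite extends to an automorphism of $K\Lambda_q$. This automorphism preserves the non-degenerate regular trace form, so it has determinant $\pm1$. The composite therefore maps $\Lambda_q$ onto itself, and so $F'(\Lambda_{q'})=\Lambda_q$.
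\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm B}]
Theorems~\ref{thm identification} and~\ref{thm twist} give a Morita equivalence which matches the modules $P_\lambda$ and commutes with the action of $E_n$. It therefore preserves the divisor $s$ attached to a character by \ref{G1}, and so it matches the unipotent characters. The unipotent character labelled by $\mu$ occurs in $KP_\lambda$ with multiplicity the Kostka number $K_{\mu'\lambda}$ (see \cite{Zelevinsky}). These numbers determine $\mu$.
\end{proof}

\begin{remark}
Theorem~\ref{thm B} also holds for $\operatorname{PGL}_n$. Indeed, the sum of the unipotent blocks of $\OO\operatorname{PGL}_n(q)$ is the image of $B_n(q)$ in those simple components for which the roots of $f_s$ have product $1$. Our equivalence preserves $s$, so it passes to these quotients.
\end{remark}

\section{Tilting bijections and separable lifts}

\begin{proof}[Proof of Theorem~\ref{thm C}]
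Choose a positive integer $m$ prime to $\ell(\ell-1)$ with $q^m\equiv q'\pmod N$. Then $q$ and $q^m$ generate the same closed subgroup of $\Z_\ell^\times$. By Theorem~\ref{thm B} we may replace $q$ by $q^m$, and so assume that $q\equiv q'\pmod N$.

Let $\Gamma$ be the completion of $k\otimes_\Z\Gamma_n$ at the point in Proposition~\ref{prop reductions}(3). The maps $\iota_q$ and $\iota_{q'}$ give two structures of a $k\sbb{X_1,\ldots,X_n}$-order on $\Gamma$. By Theorem~\ref{thm A} their reductions are Morita equivalent to the symmetric algebras $\bar B_n(q)$ and $\bar B_n(q')$. The poset $\silt\Gamma$ depends only on the ring $\Gamma$, so Proposition~\ref{prop lift} gives isomorphisms
\[
\tilt\bar B_n(q)\stackrel{\sim}{\longleftarrow}\silt\Gamma\stackrel{\sim}{\longrightarrow}\tilt\bar B_n(q').
\]
The same argument applies to each block of $\Gamma$.
\end{proof}

\begin{remark}
Derived equivalences also come in families. Lift a tilting complex over $\bar B_n(q)$ to a complex $T$ over $\Gamma$. Then, for every $q'\equiv q\pmod N$, the reduction of the single ring $\End(T)$ along $\iota_{q'}$ is derived equivalent to $\bar B_n(q')$.
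\end{remark}

To pass to arbitrary blocks we use the theorem of Bonnaf\'e and Rouquier \cite{BR}. For general linear groups it says that every block of $\OO\GL_n(q)$ is Morita equivalent to a block of
\begin{equation}\label{eqn jordan}
B_{n_1}(q^{d_1})\otimes_\OO\cdots\otimes_\OO B_{n_r}(q^{d_r})\qquad\text{for some $n_i,d_i$ with }\textstyle\sum_in_id_i=n.
\end{equation}

\begin{corollary}\label{cor finite}
Fix $n$ and $\ell$. There is a finite list of rings such that every block of every $k\GL_n(q)$ with $\ell\nmid q$ is Morita equivalent to the reduction of a ring on the list, for some structure of an order over $k\sbb{X_1,\ldots,X_j}$ with $j\leq n$. In particular these blocks have only finitely many posets of tilting complexes, up to isomorphism.
\end{corollary}
\begin{proof}
Take the blocks of the completed tensor products over $k$ of the rings $k\mathbin{\widehat\otimes}\widehat\Gamma_{n_i,u_i}$, where $\sum n_i\leq n$ and $u_i\in(\Z/N\Z)^\times$. Now apply \eqref{eqn jordan}, Theorem~\ref{thm A} and Proposition~\ref{prop lift}.
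\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm D}]
It is enough to find an $\OO\sbb X$-order $\mathbf B$ such that $\mathbf B/X\mathbf B\cong B$ and $k\sqq X\otimes_{\OO\sbb X}\mathbf B$ is separable. Indeed, $k\sbb X\otimes_{\OO\sbb X}\mathbf B$ is then the required lift. The statement on matrix sizes follows from Tits' deformation theorem \cite[(68.17)]{CuRe}, applied to the two separable specialisations $KB$ and $k\sqq X\otimes\mathbf B$.

The existence of $\mathbf B$ passes to tensor products. It also passes to direct factors and to Morita equivalent orders, since idempotents and projective modules lift. By \eqref{eqn jordan} and Theorem~\ref{thm identification} we may therefore replace $B$ by $\Lambda_q$. Let $L>q$ be a power of $\ell$, and set
\[
h=(1-X)\,x^q+X\,x^L\in\OO\sbb X[x],\qquad\mathbf B=\Gamma(h).
\]
By Proposition~\ref{prop reductions}(1) this is an $\OO\sbb X$-order, and it reduces to $\Lambda_q$ modulo $X$.

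Let $\theta\in k[X][x]$ be the $n!$-fold iterate of the reduction of $h$. At $X=1$ the polynomial $\theta(x)-x$ specialises to $x^{L^{n!}}-x$, which has the same degree and no repeated roots. Hence $\theta(x)-x$ has no repeated roots in an algebraic closure $\Omega$ of $k\sqq X$.

Let $y$ be a point of $\Omega\otimes E_n(h)$, and suppose that $J(m_y)=0$. Then $Q_c^j=1$ for some cycle $c$ and some $j\geq1$ with $jd_c\leq n$. For $\xi\in c$ we get $\theta(\xi)=\xi$ and $\theta'(\xi)=Q_c^{n!/d_c}=1$. So $\xi$ is a repeated root, which is impossible. Therefore Proposition~\ref{prop reductions}(2) gives $\Omega\otimes\mathbf B\cong\prod_y\Sigma_y$.

The roots belonging to $y$ are congruent to $1$ in the valuation ring of $\Omega$. So each $Q_c$ is congruent to $q^{d_c}$, and in particular is non-zero. By \S\ref{section schur} all the algebras $\Sigma_y$ are semisimple, which completes the proof.
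\end{proof}

\begin{thebibliography}{BMM93}

\bibitem[BG08]{BG} N.~Barnea and Y.~Ginosar, A separable deformation of the quaternion group algebra, \emph{Proc. Amer. Math. Soc.} 136 (2008).

\bibitem[BLM90]{BLM} A.~Beilinson, G.~Lusztig and R.~MacPherson, A geometric setting for the quantum deformation of $GL_n$, \emph{Duke Math. J.} 61 (1990).

\bibitem[BR03]{BR} C.~Bonnaf\'e and R.~Rouquier, Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig, \emph{Publ. Math. IH\'ES} 97 (2003).

\bibitem[BMO12]{BMO} C.~Broto, J.~M\o ller and B.~Oliver, Equivalences between fusion systems of finite groups of Lie type, \emph{J. Amer. Math. Soc.} 25 (2012).

\bibitem[BMM93]{BMM} M.~Brou\'e, G.~Malle and J.~Michel, Generic blocks of finite reductive groups, \emph{Ast\'erisque} 212 (1993).

\bibitem[BM89]{BM} M.~Brou\'e and J.~Michel, Blocs et s\'eries de Lusztig dans un groupe r\'eductif fini, \emph{J. Reine Angew. Math.} 395 (1989).

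\bibitem[Bru24]{Brundan} J.~Brundan, The $q$-Schur category and polynomial tilting modules for quantum $GL_n$, preprint, 2024.

\bibitem[BDK01]{BDK} J.~Brundan, R.~Dipper and A.~Kleshchev, Quantum linear groups and representations of $GL_n(\F_q)$, \emph{Mem. Amer. Math. Soc.} 149 (2001).

\bibitem[BK09]{BK} J.~Brundan and A.~Kleshchev, Blocks of cyclotomic Hecke algebras and Khovanov--Lauda algebras, \emph{Invent. Math.} 178 (2009).

\bibitem[CR08]{CR} J.~Chuang and R.~Rouquier, Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification, \emph{Ann. of Math.} 167 (2008).

\bibitem[CR87]{CuRe} C.~W.~Curtis and I.~Reiner, \emph{Methods of representation theory, Vol.~II}, Wiley, 1987.

\bibitem[DJ89]{DJ} R.~Dipper and G.~James, The $q$-Schur algebra, \emph{Proc. London Math. Soc.} 59 (1989).

\bibitem[DF74]{DF} J.~D.~Donald and F.~J.~Flanigan, A deformation-theoretic version of Maschke's theorem for modular group algebras: the commutative case, \emph{J. Algebra} 29 (1974).

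\bibitem[Dri91]{Drinfeld} V.~G.~Drinfeld, On quasitriangular quasi-Hopf algebras and a group closely connected with $\operatorname{Gal}(\bar\Q/\Q)$, \emph{Leningrad Math. J.} 2 (1991).

\bibitem[Eis21]{Eisele} F.~Eisele, Bijections of silting complexes and derived Picard groups, arXiv:2101.06258.

\bibitem[Ete24]{Eteve} A.~Eteve, Free monodromic Hecke categories and their categorical traces, preprint, 2024.

\bibitem[GS97]{GS} M.~Gerstenhaber and M.~E.~Schaps, Hecke algebras, $U_qsl_n$, and the Donald--Flanigan conjecture for $S_n$, \emph{Trans. Amer. Math. Soc.} 349 (1997).

\bibitem[Gne22]{Gnedin} W.~Gnedin, Silting theory under change of rings, preprint, 2022.

\bibitem[Gre55]{Green} J.~A.~Green, The characters of the finite general linear groups, \emph{Trans. Amer. Math. Soc.} 80 (1955).

\bibitem[Hel20]{Helm} D.~Helm, Curtis homomorphisms and the integral Bernstein center for $\GL_n$, \emph{Algebra Number Theory} 14 (2020).

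\bibitem[HM18]{HM} D.~Helm and G.~Moss, Converse theorems and the local Langlands correspondence in families, \emph{Invent. Math.} 214 (2018).

\bibitem[HL80]{HL} R.~B.~Howlett and G.~I.~Lehrer, Induced cuspidal representations and generalised Hecke rings, \emph{Invent. Math.} 58 (1980).

\bibitem[Iha94]{Ihara} Y.~Ihara, On the embedding of $\operatorname{Gal}(\bar\Q/\Q)$ into $\widehat{GT}$, in \emph{The Grothendieck theory of dessins d'enfants}, London Math. Soc. Lecture Note Ser. 200, 1994.

\bibitem[JS95]{JS} A.~Joyal and R.~Street, The category of representations of the general linear groups over a finite field, \emph{J. Algebra} 176 (1995).

\bibitem[LS23]{LS} T.-J.~Li and J.~Shotton, On endomorphism algebras of Gelfand--Graev representations II, \emph{Bull. London Math. Soc.} 55 (2023).

\bibitem[MR70]{MR} B.~Mazur and L.~Roberts, Local Euler characteristics, \emph{Invent. Math.} 9 (1970).

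\bibitem[Ric91]{Rickard} J.~Rickard, Lifting theorems for tilting complexes, \emph{J. Algebra} 142 (1991).

\bibitem[Rou24]{Rouquier} R.~Rouquier, Modular representations of finite groups and Lie theory, \emph{J. Algebra} 656 (2024).

\bibitem[Tur02]{Turner} W.~Turner, Equivalent blocks of finite general linear groups in non-describing characteristic, \emph{J. Algebra} 247 (2002).

\bibitem[Zel81]{Zelevinsky} A.~V.~Zelevinsky, \emph{Representations of finite classical groups: a Hopf algebra approach}, Lecture Notes in Math. 869, Springer, 1981.

\bibitem[Zhu25]{Zhu} X.~Zhu, Tame categorical local Langlands correspondence, preprint, 2025.

\end{thebibliography}

\end{document}
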